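\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{corstrata}{Corollary~\ref{cor:strata}}
\newtheorem*{corspecial}{Corollary~\ref{cor:special}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Ob}{\overline{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fL}{\mathfrak{L}}
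\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\title{Strata and parahoric Kazhdan--Lusztig maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G07; Secondary 17B08, 20F55, 22E67}

\begin{document}

\begin{abstract}
Suppose $G$ is a connected reductive complex group with Weyl group $W$. An element of $G$ gives rise to an irreducible representation of $W$, through Springer theory, and to a conjugacy class in $W$, through a parahoric Kazhdan--Lusztig map. The fibers of the first assignment are the strata of $G$, and Lusztig conjectured that the second assignment has the same fibers. We (a) prove this conjecture, (b) prove its twisted analogue, and (c) deduce that the Kazhdan--Lusztig map at a special vertex of a twisted loop group is injective. The argument treats all types at once.
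\end{abstract}

\maketitle

\section*{Introduction}

Suppose $G$ is a connected reductive complex group with Weyl group $W$. An element of $G$ gives rise to both an irreducible representation of $W$ and a conjugacy class in $W$. Lusztig conjectured~\cite[6.4]{L15} that these two invariants determine each other. We prove this, and we prove the corresponding statement in the presence of a diagram automorphism.

\subsection*{The map \texorpdfstring{$\KL$}{KL}}
From now on $G$ is almost simple and simply connected, with Lie algebra $\fg$. Choose a pinning of $G$ with maximal torus $A$, put $\fa=\operatorname{Lie}A$, and let $\theta$ be a pinned automorphism, possibly trivial. Let $T$ be the identity component of $A^\theta$. The group $W_0=W^\theta$ acts faithfully on $V=X_*(T)\otimes\mathbb{R}$.

Let $F=\C(\!(t)\!)$, let $\Fb$ be the field of Puiseux series, and let $\sigma$ be the automorphism $t^r\mapsto e^{2\pi ir}t^r$ of $\Fb$ over $F$. Put
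$$\cG=G(\Fb)^{\theta\sigma}\qquad\text{and}\qquad\fL=\fg(\Fb)^{\theta\sigma}.$$
These are the $F$-points of a quasi-split form of $G$ and of its Lie algebra. If $\gamma\in\fL$ is regular semisimple, then $\gamma$ is $G(\Fb)$-conjugate to some $X\in\fa(\Fb)$, and there is a unique $w\in W$ with $w\theta\sigma(X)=X$. The $W$-conjugacy class of $w\theta$ depends only on the $G(\Fb)$-conjugacy class of $\gamma$. We call it the \emph{type} of $\gamma$, and we write $(W\theta)_\sim$ for the set of $W$-conjugacy classes in $W\theta$.

A point $x\in V$ determines a parahoric subalgebra $\fp_x\subset\fL$ with pro-nilpotent radical $\fp_x^+$ and reductive quotient $\fl_x$. By a \emph{pair} we mean $\xi=(x,O)$, where $x\in V$ and $O$ is a nilpotent orbit in $\fl_x$. Let $K_\xi$ be the preimage in $\fp_x$ of the closure $\Ob$, and put
$$\cU_\xi=\Ad(\cG)K_\xi .$$
The generic elements of $K_\xi$ are regular semisimple and all have the same type (see Section~\ref{sec:generic}). This type is denoted $\KL(\xi)$. The construction is due to Kazhdan and Lusztig~\cite[\S9]{KL}.

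\subsection*{The representations \texorpdfstring{$E_\xi$}{E} and strata}
The Weyl group $W_x$ of $\fl_x$ is a reflection subgroup of $W_0$. Let $E^0_\xi$ be the Springer representation of $W_x$ attached to $O$ and the trivial local system, normalized so that the regular orbit gives the trivial representation. Truncated induction produces an irreducible representation
$$E_\xi=j_{W_x}^{W_0}E^0_\xi .$$

Suppose $g\in G\theta\subset G\rtimes\langle\theta\rangle$ has Jordan decomposition $g=g_sg_u$. The centralizer of $g_s$ in $\fg$ can be identified with some $\fl_x$, and then $\log g_u$ determines a pair $\xi$ (see Section~\ref{sec:strata}). The representation $E_g=E_\xi$ is the one that Lusztig attaches to $g$ in~\cite{L15} when $\theta=1$, and in~\cite{L20} in general. The \emph{strata} of $G\theta$ are the nonempty fibers of $g\mapsto E_g$. We also put $\KL(g)=\KL(\xi)$.

\subsection*{The comparison of \texorpdfstring{$\KL(\xi)$ with $E_\xi$}{KL with E} and applications}
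In Section~\ref{sec:proof} we prove

\begin{thmmain}
For pairs $\xi$ and $\xi'$ the following are equivalent:
$$\text{\textup{(a)} }\KL(\xi)=\KL(\xi');\qquad
\text{\textup{(b)} }\cU_\xi=\cU_{\xi'};\qquad
\text{\textup{(c)} }E_\xi\cong E_{\xi'}.$$
\end{thmmain}

Several cases of this are known when $\theta=1$. For $x=x'=0$, the implication (a)$\Rightarrow$(c) is the injectivity of the original Kazhdan--Lusztig map. This was conjectured in~\cite{KL}. Following computations of Spaltenstein (see, for example,~\cite{Sp88}), it was proved by Yun~\cite[Theorem~1.11]{Yun}, who treats the classical and exceptional groups separately. Spaltenstein also computed the parahoric maps for the classical groups~\cite[Theorem~8.11]{Sp92}. The result closest to ours is due to Chua~\cite{Chua}. Using global Springer theory, he shows that if $O$ is \emph{special}, then $\KL(\xi)$ is the value of the Kazhdan--Lusztig map of the dual group at the orbit whose Springer representation is $E_\xi$. Together with Yun's theorem this gives (a)$\Leftrightarrow$(c) when $\theta=1$ and both orbits are special, and hence part of Lusztig's conjecture.

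Theorem~\ref{thm:main} places no condition on the orbits or on $\theta$. In Section~\ref{sec:applications} we draw two consequences. The case $\theta=1$ of the first is Lusztig's conjecture.

\begin{corstrata}
The map $\KL\colon G\theta\to(W\theta)_\sim$ is well defined, and its nonempty fibers are the strata of $G\theta$.
\end{corstrata}

The second extends Yun's injectivity theorem to twisted loop groups. Recall that the point $x$ is called \emph{special} if $W_x=W_0$.

\begin{corspecial}
If $x$ is special, then $O\mapsto\KL(x,O)$ is injective. Moreover, $\cU_{(x,O')}\subset\cU_{(x,O)}$ if and only if $O'\subset\Ob$.
\end{corspecial}

The proof of Theorem~\ref{thm:main} has three steps. In Section~\ref{sec:types} we show that (a) and (b) are equivalent. In Section~\ref{sec:classes} we recover $E_\xi$ from the $T$-equivariant classes of subvarieties of $\cU_\xi$; this is the main step. In Section~\ref{sec:proof} we recover $\cU_\xi$ from $E_\xi$ by integrating over subvarieties of affine Springer fibers. The results of Spaltenstein, Yun, and Chua quoted above are not used.

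\begin{remark*}
For an arbitrary connected reductive group, $E_g$ and $\KL(g)$ depend only on the image of $g$ in the adjoint group, and both are computed one simple factor at a time. Thus Corollary~\ref{cor:strata} gives Lusztig's conjecture for every connected reductive complex group.
\end{remark*}

\section{Notation and some known results}

\subsection{Notation}\label{sec:notation}
We refer to~\cite[Chapter~8]{Kac} and~\cite{PR} for the structure of $\fL$ and $\cG$ recalled here.

For $\beta\in X^*(T)$ and $r\in\Q$, let $\fg_{\beta,r}$ be the part of the $\beta$-weight space of $\fg$ on which $\theta$ acts by $e^{-2\pi ir}$. Then $\fL$ is the completed sum of the spaces $t^r\fg_{\beta,r}$. If $\beta\neq0$ and $\fg_{\beta,r}\neq0$, then $a=\beta+r$ is an affine root, and its root space $\fL_a=t^r\fg_{\beta,r}$ is a line. The subalgebras $\fp_x$, $\fp_x^+$, and $\fl_x$ are the completed sums of the $t^r\fg_{\beta,r}$ for which $\beta(x)+r$ is, respectively, nonnegative, positive, and zero. The parahoric subgroup $P_x\subset\cG$ acts on $\fl_x=\fp_x/\fp_x^+$ through its reductive quotient $L_x$, a connected group with maximal torus $T$.

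For $Y,Z\in\fg(\Fb)$ let $\langle Y,Z\rangle$ be the constant term of their Killing product. The annihilator of $\fp_x^+$ in $\fL$ for this pairing is $\fp_x$. A \emph{lattice} is a $\C[[t]]$-lattice.

Fix an alcove $C\subset V$, with Iwahori subgroup $I$, and let $\fn$ be the pro-nilpotent radical of $\operatorname{Lie}I$. The affine Weyl group $W_{\mathrm{aff}}$ is a Coxeter group with length function $\ell$. It acts on $T$ through its quotient $W_0$, and the stabilizer of $x$ maps isomorphically onto $W_x$. Each $y\in W_{\mathrm{aff}}$ has a representative $\dot y\in\cG$ with coefficients in $\Qb$. Conjugating a pair by $\dot y$ does not change $\KL(\xi)$, $\cU_\xi$, or $E_\xi$. So, except in Section~\ref{sec:strata}, \emph{we assume that $x$ lies in the closure of $C$}. Then $I$ maps onto a Borel subgroup $B_x$ of $L_x$, and $\fn_x=\fn/\fp_x^+$ is the nilradical of $\operatorname{Lie}B_x$.

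Let $W^x$ be the set of $y\in W_{\mathrm{aff}}$ that have minimal length in $yW_x$. These are the elements that carry the positive roots of $L_x$ to positive affine roots, and they satisfy $\dot y^{-1}I\dot y\cap P_x\subset I$. The space $\cG/P_x$ is the disjoint union of the cells $I\dot yP_x/P_x$ for $y\in W^x$. Let $U_y\subset I$ be the exponential of the sum of the $\fL_a$ with $a>0$ and $y^{-1}a<0$. Then $u\mapsto u\dot yP_x$ is an isomorphism from $U_y$ onto the cell of $y$. The union $\cF_k$ of the cells with $\ell(y)\leq k$ is a projective variety.

For a simple reflection $s$, let $P_s\supset I$ be the corresponding parahoric subgroup, so that $P_s/I\cong\mathbb{P}^1$. Let $\fm_s$ be the pro-nilpotent radical of $\operatorname{Lie}P_s$. If $a_s$ is the simple affine root of $s$, then $\fn=\fL_{a_s}\oplus\fm_s$. The gradient of $a_s$ is denoted $\alpha_s$.

\subsection{Cylinders and generic points}\label{sec:generic}
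A \emph{closed cylinder} in a lattice $M$ is the preimage of a closed subvariety of $M/t^NM$ for some $N$. It is \emph{irreducible} if that subvariety is.

The pinning provides $G$ with a $\Qb$-structure, so an element of $\fL$ has countably many complex coordinates. Suppose $K$ is an irreducible closed cylinder defined over $\Qb$. We call $\gamma\in K$ \emph{generic} if every polynomial over $\Qb$ in the coordinates that vanishes at $\gamma$ vanishes on $K$. Put $\Gamma=\Aut(\C/\Qb)$.

\begin{lemma}\label{lem:generic}
Let $K$ be an irreducible closed cylinder in a lattice $M$, and let $K_1,K_2,\ldots$ be closed cylinders in $M$, none of which contains $K$. Then some point of $K$ lies in none of the $K_n$. If $K$ is defined over $\Qb$, then this point may be taken to be generic, and $\Gamma$ acts transitively on the generic points of $K$.
\end{lemma}

\begin{proof}
All of these cylinders are defined over one countable algebraically closed subfield $k$ of $\C$. The coordinate ring of $K$ over $k$ is a countable domain, and any $k$-embedding of it in $\C$ gives the required point. Transitivity holds because an isomorphism between countable subfields of $\C$ extends to an automorphism of $\C$.
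\end{proof}

The group $\Gamma$ acts on $\Fb$ through the coefficients. The resulting actions on $G(\Fb)$ and $\fg(\Fb)$ commute with $\theta$ and $\sigma$. Hence $\Gamma$ preserves $\cG$, $\fL$, and types. Since nilpotent orbits are defined over $\Qb$, it also preserves $K_\xi$ and $\cU_\xi$.

The cylinder $K_\xi$ contains the lattice $\fp_x^+$, so the discriminant does not vanish identically on it. Therefore its generic points are regular semisimple. By Lemma~\ref{lem:generic} they all have the same type, and this type is $\KL(\xi)$. For $\theta=1$, the class $\KL(\xi)$ is usually defined as the common type of the elements in a nonempty open subset of $K_\xi$; see~\cite[\S9]{KL} and~\cite[\S2]{Chua}. Such a subset contains a generic point, so the definitions agree.

For a lattice $M\subset\fL$ and $k\geq0$, put
$$\cX_k(M)=\{(\gamma,gP_x)\in M\times\cF_k \mid \Ad(g^{-1})\gamma\in K_\xi\}.$$
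Every sufficiently small lattice $\Lambda\subset M$ satisfies $\Ad(g^{-1})\Lambda\subset\fp_x^+$ for all $gP_x\in\cF_k$. For such a $\Lambda$, the set $\cX_k(M)$ is the preimage of a closed subvariety of $(M/\Lambda)\times\cF_k$. Let $\pr$ denote projection to the first factor. Since $\cF_k$ is projective,
\begin{equation}\label{eq:union}
M\cap\cU_\xi=\bigcup_{k\geq0}\pr\cX_k(M)
\end{equation}
is a countable union of closed cylinders.

\begin{lemma}\label{lem:onepoint}
If some generic point of $K_{\xi'}$ lies in $\cU_\xi$, then $\cU_{\xi'}\subset\cU_\xi$.
\end{lemma}

\begin{proof}
Since $\cU_\xi$ is $\Gamma$-stable, it contains every generic point of $K_{\xi'}$. Take $M=\fp_{x'}$ in~\eqref{eq:union}. By Lemma~\ref{lem:generic}, one of the cylinders $\pr\cX_k(M)$ contains $K_{\xi'}$.
\end{proof}

\subsection{Joseph polynomials}\label{sec:joseph}
Chow groups and cohomology have rational coefficients. Let $R=\bigoplus_m R_m$ be the symmetric algebra of $X^*(T)\otimes\Q$. We use the equivariant Chow groups $A^T_*$ of~\cite{EG}. If $M$ is a finite-dimensional representation of $T$, then $A^T_*(M)=R$, and a $T$-stable irreducible subvariety $Z$ of codimension $m$ has a class $[Z]\in R_m$. We normalize so that the origin in a line of weight $\beta$ has class $\beta$. Classes are unchanged by taking preimages under surjections of representations. Hence a $T$-stable irreducible closed cylinder in $\fn$ also has a class in $R$. We will need the following result of Brion~\cite[Theorem~6.1]{Brion}.

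\begin{enumerate}[label=(B)]
\item If a connected solvable linear algebraic group with maximal torus $T$ acts on a variety $Y$, then the $R$-module $A^T_*(Y)$ is generated by the classes of the irreducible closed subvarieties that are stable under this group.
\end{enumerate}

Fix a pair $\xi=(x,O)$. For a nilpotent $e\in\fl_x$, let $\cB^x_e\subset L_x/B_x$ be its Springer fiber. Let $d=d_\xi$ be the dimension of $\cB^x_e$ for $e\in O$. Chern classes give a homomorphism $R\to H^*(\cB^x_e)$ that doubles degrees. The following facts are classical.

\begin{enumerate}[label=(S\arabic*)]
\item The irreducible components of $\fn_x\cap O$ have dimension $\frac12\dim O$, that is, codimension $d$ in $\fn_x$~\cite[\S3.3]{CG}. The classes of their closures span a $W_x$-submodule of $R_d$ isomorphic to $E^0_\xi$~\cite{Joseph,Hotta}.
\item The representation $E^0_\xi$ occurs once in $R_d$ and does not occur in lower degree~\cite{BM}. For fixed $x$, it determines $O$.
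\item For every nilpotent $e$, the map $R\to H^*(\cB^x_e)$ is $W_x$-equivariant~\cite{HS}. If $e\in O$, then it is injective on the copy of $E^0_\xi$ in $R_d$.
\item The $W_0$-submodule of $R_d$ generated by this copy is irreducible. It occurs once in $R_d$ and does not occur in lower degree. By definition it is $j_{W_x}^{W_0}E^0_\xi$; see~\cite{LS} or~\cite[Theorem~5.2.6]{GP}.
\end{enumerate}
For the second assertion of (S3), note that $R_d\to H^{2d}(\cB^x_e)$ is nonzero on the $d$th power of an ample class. Its image lies in the invariants of the centralizer of $e$, and these form the irreducible representation $E^0_\xi$. Now apply (S2).

From now on $E^0_\xi\subset E_\xi$ denote these subspaces of $R_d$. By (S4), $E_\xi$ and $E_{\xi'}$ are isomorphic if and only if they are equal. Define homogeneous ideals of $R$ by
$$J^0_\xi=\operatorname{image}\big(A^T_*(\fn_x\cap\Ob)\to A^T_*(\fn_x)\big)
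\qquad\text{and}\qquad J_\xi=\sum_{w\in W_0}wJ^0_\xi .$$
Applying (S1) to each orbit in $\Ob$, we find that
\begin{equation}\label{eq:lowest}
E_\xi\text{ is the nonzero homogeneous component of }J_\xi\text{ of lowest degree.}
\end{equation}

\begin{lemma}\label{lem:section}
Let $Y$ be a variety with a principal $B_x$-bundle. Suppose the associated vector bundle with fiber $\fn_x$ has a section that does not meet the associated bundle with fiber $\fn_x\cap\Ob$. Then the characteristic homomorphism $R\to H^*(Y)$ vanishes on $J^0_\xi$.
\end{lemma}

\begin{proof}
The section factors this homomorphism as $R=H^*_{B_x}(\fn_x)\to H^*_{B_x}(\fn_x\smallsetminus\Ob)\to H^*(Y)$. Since $B_x$-equivariant and $T$-equivariant cohomology agree, the first map kills $J^0_\xi$.
\end{proof}

\section{Two applications of Theorem~\ref{thm:main}}\label{sec:applications}

The results of this section are not used in the later ones.

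\subsection{The strata are the fibers of \texorpdfstring{$\KL$}{KL}}\label{sec:strata}
Replacing every $t^r$ by $1$ identifies $\fl_x$ with a subalgebra of $\fg$ that contains $\operatorname{Lie}T$. We say that a pair $(x,O)$ is \emph{attached} to $g\in G\theta$ if, after replacing $g$ by a $G$-conjugate, we have $g_s\in T\theta$, $\fl_x=\fg^{g_s}$, and $\log g_u\in O$.

\begin{lemma}
Every $g\in G\theta$ has a pair attached to it, and every pair is attached to some $g\in G\theta$.
\end{lemma}

\begin{proof}
A semisimple automorphism preserves a Borel subgroup and a maximal torus in it~\cite[7.5]{St}, and $A=T\cdot(1-\theta)A$. So we may assume $g_s=\exp(-2\pi iz)\theta$, where $z=x_1+ix_2$ with $x_1,x_2\in V$. This element acts on $\fg_{\beta,r}$ by $e^{-2\pi i(\beta(z)+r)}$. Put $x=x_1+\varepsilon x_2$ with $\varepsilon>0$ small. An affine root $\beta+r$ vanishes at $x$ exactly when $\beta(x_1)+r=0=\beta(x_2)$, that is, when $\beta(z)+r=0$. Hence $\fl_x=\fg^{g_s}$. Conversely, $(x,O)$ is attached to $\exp(-2\pi ix)\theta\cdot\exp(e)$ for any $e\in O$.
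\end{proof}

If $\xi$ is attached to $g$, then $W_x$ is the Weyl group of the connected centralizer of $g_s$, and $E^0_\xi$ is the Springer representation of $g_u$ in this centralizer. Thus $E_\xi$ is Lusztig's representation $E_g$ of~\cite{L15,L20}, which depends only on the conjugacy class of $g$.

\begin{cor}\label{cor:strata}
The map $\KL\colon G\theta\to(W\theta)_\sim$ is well defined, and its nonempty fibers are the strata of $G\theta$.
\end{cor}

\begin{proof}
Let $\xi$ and $\xi'$ be attached to $g$ and $g'$. By Theorem~\ref{thm:main}, we have $\KL(\xi)=\KL(\xi')$ if and only if $E_g\cong E_{g'}$. The case $g=g'$ gives the first assertion, and the general case gives the second.
\end{proof}

\begin{example}
Let $G=\mathrm{Sp}_4$ and $\theta=1$, with positive roots $\varepsilon_1\pm\varepsilon_2$, $2\varepsilon_1$, and $2\varepsilon_2$. Let $\xi$ consist of the origin and the minimal orbit, which is not special. Let $\xi'$ consist of a vertex with reductive quotient $\mathrm{SL}_2\times\mathrm{SL}_2$ and the zero orbit. Then $d_\xi=d_{\xi'}=2$, but $E_\xi$ is spanned by $\varepsilon_1^2-\varepsilon_2^2$ while $E_{\xi'}$ is spanned by $\varepsilon_1\varepsilon_2$. Accordingly, $\KL(\xi)$ and $\KL(\xi')$ differ. They are the classes of the reflections in the long and the short roots, respectively.
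\end{example}

\subsection{The map \texorpdfstring{$\KL$}{KL} at a special point is injective}

\begin{cor}\label{cor:special}
If $x$ is special, then $O\mapsto\KL(x,O)$ is injective. Moreover, $\cU_{(x,O')}\subset\cU_{(x,O)}$ if and only if $O'\subset\Ob$.
\end{cor}

\begin{proof}
Write $\xi=(x,O)$ and $\xi'=(x,O')$. Since $W_x=W_0$, we have $E_\xi=E^0_\xi$. Injectivity now follows from Theorem~\ref{thm:main} and (S2).

If $O'\subset\Ob$, then clearly $\cU_{\xi'}\subset\cU_\xi$. Suppose instead that some $e'\in O'$ lies outside $\Ob$. The section of $L_x\times^{B_x}\fn_x$ over $\cB^x_{e'}$ defined by $e'$ satisfies the hypothesis of Lemma~\ref{lem:section}. So $R\to H^*(\cB^x_{e'})$ kills $J^0_\xi$. By (S3) and the equality $W_x=W_0$, it kills $J_\xi$ but not $E_{\xi'}$. Thus $J_{\xi'}\not\subset J_\xi$, and Corollary~\ref{cor:ideals} shows that $\cU_{\xi'}\not\subset\cU_\xi$.
\end{proof}

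Suppose $x$ is special and $\gamma$ is generic in $K_{(x,O')}$. By Lemma~\ref{lem:onepoint} and Corollary~\ref{cor:special}, if a conjugate of $\gamma$ lies in $\fp_x$ and has image in $O$, then $O'\subset\Ob$. In the language of~\cite{Yun}, the orbit $O'$ is the unique minimal reduction type of $\gamma$.

\section{The class \texorpdfstring{$\KL(\xi)$}{KL} and the set \texorpdfstring{$\cU_\xi$}{U} determine each other}\label{sec:types}

For $w\in W$ put
$$\fa_w=\fa(\Fb)^{w\theta\sigma}=\Big\{\sum_r X_rt^r\in\fa(\Fb)\ \Big|\ w\theta X_r=e^{-2\pi ir}X_r\text{ for all }r\Big\}.$$
Let $\fa_w^+$ and $\fa_w^{\geq0}$ be the lattices in $\fa_w$ in which only the exponents $r>0$, respectively $r\geq0$, occur. They are defined over $\Qb$, and each is the annihilator of the other for $\langle\,,\,\rangle$.

\subsection{Generic points have generic eigenvalues}
The next lemma plays the role of the density results for shallow elements in~\cite{Yun} and~\cite{Chua}. We give a direct proof that allows $\theta\neq1$.

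\begin{lemma}\label{lem:eigen}
Let $\gamma$ be a generic point of $K_\xi$. If $g\in G(\Fb)$ and $X=\Ad(g^{-1})\gamma$ lies in $\fa_w$, then $X$ is a generic point of $\fa_w^+$.
\end{lemma}

\begin{proof}
The image of $\gamma$ in $\fl_x$ is nilpotent, so $\ad\gamma$ is nilpotent on $\fp_x/t\fp_x$. Hence every root of $A$ takes a value of positive valuation on $X$, and $X\in\fa_w^+$.

Since $X$ is regular, $g^{-1}\theta\sigma(g)$ normalizes $A$ and has image $w$ in $W$. So $\Ad(g)$ identifies $\fa_w$ with the centralizer of $\gamma$ in $\fL$. For $Y\in\fL$, let $\pi(Y)$ be the $\fa$-component of $\Ad(g^{-1})Y$ in the root space decomposition. Then $\pi\colon\fL\to\fa_w$ is $F$-linear and surjective, and
$$\langle\pi(Y),Z\rangle=\langle Y,\Ad(g)Z\rangle\qquad\text{for all }Z\in\fa_w .$$
If $Z\in\fa_w$ annihilates the lattice $\pi(\fp_x^+)$, then $\Ad(g)Z\in\fp_x$. The adjoint action of this element preserves a lattice, so its eigenvalues are integral, and $Z\in\fa_w^{\geq0}$. Taking annihilators is an inclusion-reversing involution on the lattices in $\fa_w$. Therefore
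\begin{equation}\label{eq:onto}
\fa_w^+\subset\pi(\fp_x^+).
\end{equation}

Write $\gamma=e+\gamma^+$ with $e\in\fl_x$ and $\gamma^+\in\fp_x^+$. Because $\gamma$ is generic, the coordinates of $\gamma^+$ are algebraically independent over $\Qb(e)$. Thus for every $Y\in\fp_x^+$ there is a $\Qb$-linear derivation $\partial$ of $\C$ with $\partial\gamma=Y$. Here $\partial$ is applied to coefficients, which makes it a derivation of $\Fb$. If $\varphi\in\Qb[\fg]^G$, then applying $\partial$ to $\varphi(X)=\varphi(\gamma)$ gives
$$d\varphi_X(\partial X)=d\varphi_\gamma(Y)=d\varphi_X(\Ad(g^{-1})Y)=d\varphi_X(\pi(Y)).$$
The last equality holds because $d\varphi_X$ vanishes on the image of $\ad X$. Since $X$ is regular, the forms $d\varphi_X$ span the dual of $\fa(\Fb)$. Hence $\partial X=\pi(Y)$.

By~\eqref{eq:onto}, every element of $\fa_w^+$ equals $\partial X$ for some $\Qb$-linear derivation $\partial$ of $\C$. Suppose some of the coordinates $z_1,\ldots,z_n$ of $X$ satisfy a nonzero polynomial $h$ over $\Qb$, and take $h$ of least degree. Apply to $h(z_1,\ldots,z_n)=0$ a derivation that sends one of these coordinates to $1$ and the others to $0$. We find that each partial derivative of $h$ vanishes at $(z_1,\ldots,z_n)$. This contradicts the choice of $h$.
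\end{proof}

\subsection{The equivalence of (a) and (b)}

\begin{prop}\label{prop:ab}
We have $\KL(\xi)=\KL(\xi')$ if and only if $\cU_\xi=\cU_{\xi'}$.
\end{prop}

\begin{proof}
Let $\gamma\in K_\xi$ and $\gamma'\in K_{\xi'}$ be generic.

Suppose both have the type of $w\theta$. They are then $G(\Fb)$-conjugate to elements $X$ and $X'$ of $\fa_w$. By Lemmas~\ref{lem:eigen} and~\ref{lem:generic} there is $\tau\in\Gamma$ with $\tau X=X'$. So $\tau\gamma$ and $\gamma'$ are $G(\Fb)$-conjugate. The field $F$ has cohomological dimension one, so $H^1(F,S)$ vanishes for every $F$-torus $S$~\cite[III.2]{Serre}. Consequently $\tau\gamma$ and $\gamma'$ are $\cG$-conjugate. Since $\tau\gamma$ is generic in $K_\xi$, Lemma~\ref{lem:onepoint} gives both inclusions between $\cU_\xi$ and $\cU_{\xi'}$.

Now suppose $\cU_\xi=\cU_{\xi'}$. Choose generators $\varphi_1,\varphi_2,\ldots$ of $\Qb[\fg]^G$. For $Y\in\fL$, let $\chi(Y)$ be the countable family of all coefficients of the series $\varphi_n(Y)$. On $\fp_x$, each of these coefficients is a polynomial over $\Qb$ in the coordinates. So a polynomial relation over $\Qb$ holds for $\chi(\gamma)$ if and only if it holds on $\chi(K_\xi)=\chi(\cU_\xi)$. The same is true for $\gamma'$ and $\xi'$. Hence $\chi(\gamma)$ and $\chi(\gamma')$ satisfy the same relations over $\Qb$, and there is $\tau\in\Gamma$ with $\chi(\tau\gamma)=\chi(\gamma')$. The regular semisimple elements $\tau\gamma$ and $\gamma'$ are then $G(\Fb)$-conjugate, so they have the same type.
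\end{proof}

\section{The set \texorpdfstring{$\cU_\xi$}{U} determines \texorpdfstring{$E_\xi$}{E}}\label{sec:classes}

Fix a pair $\xi=(x,O)$. The goal of this section is the following result.

\begin{prop}\label{prop:classes}
If $S$ is a $T$-stable irreducible closed cylinder in $\fn$ and $S\subset\cU_\xi$, then $[S]\in J_\xi$.
\end{prop}

The proof is by induction over the cells of $\cG/P_x$. The inductive step cuts a variety with a hyperplane and then sweeps the result by a minimal parahoric subgroup. In the finite-dimensional setting, this is the operation that Joseph~\cite{Joseph} and Hotta~\cite{Hotta} use to describe the action of a simple reflection on the classes of orbital varieties.

Write $\cX_k=\cX_k(\fn)$, and let $\cX_{-1}$ be empty. Whenever $k$ and a simple reflection $s$ have been fixed, we tacitly work modulo $\Lambda=t^N\fm_s$ for a large $N$. This lattice is $P_s$-stable. So all of the spaces below are varieties, and $I$ and $P_s$ act through linear algebraic quotients. Shrinking $\Lambda$ replaces each space by a $T$-equivariant vector bundle over it, and this changes none of the classes in $R$ that we consider.

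For a $T$-stable cycle $D$ on $\fn\times\cF_k$, put $c(D)=[\pr_*D]\in R$. Let $J_k\subset R$ be the image of $\pr_*\colon A^T_*(\cX_k)\to A^T_*(\fn)$. It is an ideal, and $J_0=J^0_\xi$.

\subsection{Generators for \texorpdfstring{$J_k$}{Jk}}
Let $Z$ be a $B_x$-stable irreducible closed subvariety of $\fn_x\cap\Ob$, and let $\widetilde Z$ be its preimage in $\fn$. For $y\in W^x$ put
$$M(y,Z)=\fn\cap\Ad(\dot y)\widetilde Z
\qquad\text{and}\qquad
\Xi^\circ(y,Z)=U_y\cdot\big(M(y,Z)\times\{\dot yP_x\}\big).$$
The stabilizer of $\dot yP_x$ in $I$ is contained in $\dot yI\dot y^{-1}$, so it preserves $M(y,Z)$. Thus $\Xi^\circ(y,Z)$ is $I$-stable. Let $\Xi(y,Z)$ be its closure in $\cX_{\ell(y)}$.

\begin{lemma}\label{lem:generators}
The varieties $\Xi(y,Z)$ are irreducible. For $k\geq1$, the ideal $J_k$ is generated by $J_{k-1}$ together with the classes $c(\Xi(y,Z))$ for which $\ell(y)=k$.
\end{lemma}

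\begin{proof}
An element $y\in W^x$ preserves the signs of the roots of $L_x$. Comparing root spaces gives
$$\Ad(\dot y^{-1})\fn\cap\fp_x=\fn_x\oplus\big(\Ad(\dot y^{-1})\fn\cap\fp_x^+\big).$$
The fiber of $\cX_k$ over $\dot yP_x$ is $\fn\cap\Ad(\dot y)K_\xi$. It follows that the part of $\cX_k$ over the cell of $y$ is isomorphic to
$$U_y\times(\fn_x\cap\Ob)\times\big(\fn\cap\Ad(\dot y)\fp_x^+\big).$$
This isomorphism is $T$-equivariant when the action on the middle factor is twisted by $y$, and the outer factors are representations of $T$. The subvariety $\Xi^\circ(y,Z)$ is obtained by replacing the middle factor with $Z$, so it is irreducible. By homotopy invariance and (B), the classes of the $\Xi^\circ(y,Z)$ generate the equivariant Chow group of this part of $\cX_k$. The lemma now follows from the exact sequence
$$A^T_*(\cX_{k-1})\to A^T_*(\cX_k)\to A^T_*(\cX_k\smallsetminus\cX_{k-1})\to0,$$
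in which $\cX_k\smallsetminus\cX_{k-1}$ is the disjoint union of the parts over the cells of dimension $k$.
\end{proof}

\subsection{Cutting and sweeping}
Fix a simple reflection $s$, and write $\fm$, $a$, and $\alpha$ for $\fm_s$, $a_s$, and $\alpha_s$. Let $\lambda$ be a linear form on $\fn$ with kernel $\fm$.

Suppose $D$ is an $I$-stable irreducible closed subvariety of $\cX_{k-1}\cap(\fm\times\cF_{k-1})$. Since $P_s$ preserves $\fm$ and $P_s\cF_{k-1}\subset\cF_k$, the action of $P_s$ defines a proper map $P_s\times^ID\to\cX_k$. Let $P_s*D$ be the direct image of the fundamental cycle under this map. We extend this operation linearly to cycles with $I$-stable components.

\begin{lemma}\label{lem:sweep}
Let $\Xi\subset\cX_{k-1}$ be an $I$-stable irreducible closed subvariety on which $\lambda$ is not identically zero, and let $\dv(\lambda)$ be the divisor of $\lambda$ on $\Xi$. Then
$$c\big(P_s*\dv(\lambda)\big)=s\,c(\Xi)-c(\Xi).$$
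\end{lemma}

\begin{proof}
The components of $\dv(\lambda)$ are $I$-stable because $I$ is connected. For a $T$-stable cycle $D$ on $\fm\times\cF_k$, let $c_\fm(D)$ be the class of $\pr_*D$ in $A^T_*(\fm)=R$. Thus $c(D)=\alpha\,c_\fm(D)$. Since $\lambda$ is an invariant section of the trivial line bundle of weight $\alpha$, we also have $c(\dv(\lambda))=\alpha\,c(\Xi)$. Hence $c_\fm(\dv(\lambda))=c(\Xi)$.

Let $Y\subset\fm$ be an $I$-stable irreducible closed subvariety. The family $P_s\times^IY\subset(P_s/I)\times\fm$ is locally trivial over $P_s/I$. Its fibers over the two $T$-fixed points are $Y$ and $\Ad(\dot s)Y$, and the tangent weights at these points are $-\alpha$ and $\alpha$. By the localization formula on $\mathbb{P}^1$, its direct image in $\fm$ has class $(s[Y]-[Y])/\alpha$. Sweeping commutes with $\pr_*$, so
$$c(P_s*D)=\alpha\,c_\fm(P_s*D)=s\,c_\fm(D)-c_\fm(D)$$
whenever $P_s*D$ is defined. Take $D=\dv(\lambda)$.
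\end{proof}

\begin{lemma}\label{lem:step}
Let $y\in W^x$ have length $k\geq1$, and write $y=sy_0$ with $s$ simple and $\ell(y_0)=k-1$. Then $c(\Xi(y,Z))\in J_{k-1}+sJ_{k-1}$ for every $Z$ as above.
\end{lemma}

\begin{proof}
Note that $y_0\in W^x$, and that we may take $\dot y=\dot s\dot y_0$. The affine root $y_0^{-1}a$ is positive, and $y$ sends it to $-a$. So it is not a root of $L_x$, and therefore $\fL_a\subset\Ad(\dot y_0)\fp_x^+$. Since $\widetilde Z$ is stable under translation by $\fp_x^+$, we obtain
\begin{equation}\label{eq:split}
M(y_0,Z)=\fL_a\times M',\qquad\text{where }M'=\fm\cap\Ad(\dot y_0)\widetilde Z .
\end{equation}
On the other hand, $y^{-1}a$ is negative, so $M(y,Z)\subset\fn\cap\Ad(\dot y)\fn\subset\fm$. Since $\dot s$ preserves $\fm$, this gives
\begin{equation}\label{eq:move}
M(y,Z)=\fm\cap\Ad(\dot y)\widetilde Z=\Ad(\dot s)M' .
\end{equation}

Put $\Xi=\Xi(y_0,Z)$. By~\eqref{eq:split}, its open subset $\Xi^\circ(y_0,Z)$ is $U_{y_0}\times\fL_a\times M'$. The group $U_{y_0}$ acts trivially on $\fn/\fm$, so on this subset $\lambda$ is a coordinate on the factor $\fL_a$. The complement of this subset in $\Xi$ lies in $\cX_{k-2}$. Thus
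$$\dv(\lambda)=D_0+D',$$
where $D_0$ is the closure of $D_0^\circ=U_{y_0}\cdot(M'\times\{\dot y_0P_x\})$ and $D'$ is a cycle on $\cX_{k-2}$ with $I$-stable components.

The cycle $P_s*D'$ is supported on $\cX_{k-1}$, so $c(P_s*D')\in J_{k-1}$. The variety $P_s\times^ID_0$ has the dense open subset $\exp(\fL_a)\dot s\times D_0^\circ$. We have $U_y=\exp(\fL_a)\cdot\dot sU_{y_0}\dot s^{-1}$. So by~\eqref{eq:move}, the action map sends this open subset isomorphically onto $\Xi^\circ(y,Z)$. Hence $P_s*D_0=\Xi(y,Z)$. Lemma~\ref{lem:sweep} now gives
$$c(\Xi(y,Z))=s\,c(\Xi)-c(\Xi)-c(P_s*D'),$$
and $c(\Xi)$ belongs to $J_{k-1}$.
\end{proof}

\subsection{A proof of Proposition~\ref{prop:classes}}

\begin{proof}
The ideal $J_\xi$ contains $J_0$. It is stable under $W_0$, hence under every simple reflection of $W_{\mathrm{aff}}$. Lemmas~\ref{lem:generators} and~\ref{lem:step} show by induction that $J_k\subset J_\xi$ for all $k$.

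By~\eqref{eq:union} and Lemma~\ref{lem:generic}, there is a $k$ with $S\subset\pr\cX_k$. A proper surjective morphism induces a surjection on Chow groups with rational coefficients. The same holds equivariantly, since equivariant Chow groups are Chow groups of mixed quotients. Applying this to $\cX_k\to\pr\cX_k$, we conclude that $[S]\in J_k\subset J_\xi$.
\end{proof}

\begin{cor}\label{cor:ideals}
If $\cU_{\xi'}\subset\cU_\xi$, then $J_{\xi'}\subset J_\xi$.
\end{cor}

\begin{proof}
Write $\xi'=(x',O')$. By (B), the ideal $J^0_{\xi'}$ is generated by classes of $T$-stable irreducible closed subvarieties of $\fn_{x'}\cap\overline{O'}$. The preimage in $\fn$ of such a subvariety has the same class, and it lies in $K_{\xi'}\subset\cU_\xi$. So $J^0_{\xi'}\subset J_\xi$ by Proposition~\ref{prop:classes}. Since $J_\xi$ is $W_0$-stable, it contains $J_{\xi'}$.
\end{proof}

\section{The representation \texorpdfstring{$E_\xi$}{E} determines \texorpdfstring{$\cU_\xi$}{U}}\label{sec:proof}

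For $\gamma\in\fL$ put
$$\cB_\gamma=\{gI\in\cG/I\mid\Ad(g^{-1})\gamma\in\fn\}.$$
When $\gamma$ is topologically nilpotent, this is its affine Springer fiber. The characters of $T$ define $\cG$-equivariant line bundles on $\cG/I$, so an element of $R_m$ can be integrated over an $m$-dimensional projective subvariety. Let $N_\gamma$ be the graded subspace of $R$ whose component of degree $m$ is
$$\Big\{p\in R_m\ \Big|\ \int_Yp=0\text{ for every irreducible projective }Y\subset\cB_\gamma\text{ of dimension }m\Big\}.$$
It depends only on the $\cG$-conjugacy class of $\gamma$. It is an ideal, because the first Chern class of a line bundle on $Y$ is represented by a cycle on $Y$.

\subsection{The ideal \texorpdfstring{$N_\gamma$}{N} is \texorpdfstring{$W_0$}{W0}-stable}
The next lemma is a numerical form of Lusztig's action of the affine Weyl group on the homology of $\cB_\gamma$~\cite{L96}. It can be proved directly.

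\begin{lemma}\label{lem:stable}
The ideal $N_\gamma$ is stable under $W_0$.
\end{lemma}

\begin{proof}
Let $s$ be a simple reflection, let $p\in N_\gamma$ have degree $m\geq1$, and let $Y\subset\cB_\gamma$ be irreducible and projective of dimension $m$. It is enough to show that $\int_Y(p-sp)=0$. Write $p=p_0+\alpha_sp_1$, where $p_0$ and $p_1$ are homogeneous and $s$-invariant. Then $p-sp=2\alpha_sp_1$.

The projection $q\colon\cG/I\to\cG/P_s$ is the flag bundle of a principal bundle under the reductive quotient of $P_s$. So the classes $p_0$ and $p_1$ are pulled back from $\cG/P_s$, while $\alpha_s$ has degree $\pm2$ on the fibers of $q$.

Over $Y$, the element $\gamma$ defines a section of the line bundle with fiber $\fn/\fm_s$. Let $Y_0$ be its zero locus, which may be all of $Y$. Then $\alpha_s\cap[Y]$ is represented by an $(m-1)$-cycle $D$ on $Y_0$. For $gI\in Y_0$ we have $\Ad(g^{-1})\gamma\in\fm_s$, so the whole fiber of $q$ through $gI$ lies in $\cB_\gamma$. Thus $q^*q_*D$ is an $m$-cycle on $\cB_\gamma$. The projection formula gives
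\[
0=\int_{q^*q_*D}p=\pm2\int_Dp_1=\pm\int_Y(p-sp).\qedhere
\]
\end{proof}

\subsection{A criterion for membership in \texorpdfstring{$\cU_\xi$}{U}}
The idea of studying $\KL$ through the Springer representations that occur in the cohomology of affine Springer fibers appears in~\cite{Chua}. We need only the following statement.

\begin{prop}\label{prop:criterion}
An element $\gamma\in\fL$ lies in $\cU_\xi$ if and only if $E_\xi\not\subset N_\gamma$.
\end{prop}

\begin{proof}
Suppose $\gamma\notin\cU_\xi$. Over any projective $Y\subset\cB_\gamma$, the element $\gamma$ defines a section of the bundle with fiber $\fn_x$, and this section avoids $\fn_x\cap\Ob$. So $J^0_\xi\subset N_\gamma$ by Lemma~\ref{lem:section}. Lemma~\ref{lem:stable} then gives $E_\xi\subset J_\xi\subset N_\gamma$.

Suppose $\gamma\in\cU_\xi$. After conjugating we may assume that $\gamma\in K_\xi$. Let $e\in\Ob$ be its image. Under the identification $P_x/I=L_x/B_x$, we have $\cB^x_e\subset\cB_\gamma$. Fix $e_0\in O$. By (S3) there are $p\in E^0_\xi$ and a $d_\xi$-dimensional component $Y_0$ of $\cB^x_{e_0}$ with $\int_{Y_0}p\neq0$. Choose $h(z)\in L_x(\C(\!(z)\!))$ such that $\Ad(h(z))e_0$ specializes to $e$ at $z=0$. The cycle $h(z)Y_0$ specializes to a cycle that is supported on $\cB^x_e$ and is homologous to $Y_0$ in $L_x/B_x$. The integral of $p$ over one of its components is nonzero. Hence $p\notin N_\gamma$.
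\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For pairs $\xi$ and $\xi'$ the following are equivalent:
$$\text{\textup{(a)} }\KL(\xi)=\KL(\xi');\qquad
\text{\textup{(b)} }\cU_\xi=\cU_{\xi'};\qquad
\text{\textup{(c)} }E_\xi\cong E_{\xi'}.$$
\end{theorem}

\begin{proof}
The equivalence of (a) and (b) is Proposition~\ref{prop:ab}. If (b) holds, then $J_\xi=J_{\xi'}$ by Corollary~\ref{cor:ideals}, and so $E_\xi=E_{\xi'}$ by~\eqref{eq:lowest}. If (c) holds, then $E_\xi$ and $E_{\xi'}$ are the same subspace of $R$ by (S4), and Proposition~\ref{prop:criterion} gives (b).
\end{proof}

\end{document}
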